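# On exact WKB theoretic transformations for discrete Painlevé transcendents near simple turning points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kawai and Takei showed that the first Painlevé equation $(P_{\rm I})$ is a formal normal form of the differential Painlevé equations near a simple turning point. We show that it is an exact normal form of the discrete Painlevé equations with a small step, whether additive, $q$-difference or elliptic. On a neighborhood of a simple turning point which does not shrink with the step, a biholomorphic map with a Gevrey expansion sends each orbit into a single solution of $(P_{\rm I})$. The five Stokes multipliers of $(P_{\rm I})$ thus become exact first integrals of the difference equation. As an application we construct tritronquée solutions and prove a connection formula whose constant does not depend on the equation.

## 1. Introduction

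Sakai [Sa] placed the Painlevé equations in a larger family, which consists of additive, $q$-difference and elliptic difference equations. These are usually compared with the first Painlevé equation
$$(P_{\rm I}):\qquad \hbar^2\frac{d^2\lambda}{dt^2}=6\lambda^2+t\qquad(\hbar=\eta^{-1})$$
by a continuum limit; see [FIK] for a rigorous example. If the step is $\hbar$, such a limit sees a window $|t|=O(|\hbar|^{4/5})$, up to errors which are powers of $\hbar$. It does not control the exponentially small terms at fixed $t$ which make up the Stokes phenomenon.

For differential equations, the exact WKB analysis offers a finer comparison.

- Aoki, Kawai and Takei [KT1, AKT, KT2] constructed an invertible formal transformation to $(P_{\rm I})$ near a simple turning point.
- Iwaki [I] constructed formal transformations to $(P_{\rm II})$ and $(P_{{\rm III}'(D_7)})$ on Stokes segments.
- Takei [Ta] and Kapaev [Ka] found the connection formula of $(P_{\rm I})$, which such transformations are meant to carry to other equations.
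- Borel summability of the power series solutions is studied in [KK, ALM].

For discrete equations the closest earlier work is that of Joshi and Takei [JT1, JT2]. They describe the Stokes geometry and connection formulas of the alternate discrete $(P_{\rm I})$, using the fact that it is a Bäcklund transformation of $(P_{\rm II})$. Other individual equations are analyzed in [JL, JLL, Ho].

It is natural to ask whether $(P_{\rm I})$ is a normal form throughout Sakai's classification, and whether this holds for actual solutions. Both answers are affirmative.

**Theorem 1.1** (Theorem 4.1). *Suppose that a discrete Painlevé equation with step $\hbar$ has a simple turning point. For all small $\hbar\ne0$, a biholomorphic change of the dependent and independent variables, defined on a fixed neighborhood of that point, maps every orbit in the neighborhood into one solution of $(P_{\rm I})$. It has a Gevrey asymptotic expansion in $\hbar$. The correspondence of solutions extends to a fixed neighborhood of a compact curve, and so includes solutions of $(P_{\rm I})$ with poles.*

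**Theorem 1.2** (Theorem 5.1). *Along each Stokes curve from the turning point there are two exact solutions asymptotic to the power series solution. Their difference is*
$$\pm\frac{i}{2\sqrt\pi}\,\hbar^{1/2}\bigl(e_-(t)+o(1)\bigr)e^{-\phi(t)/\hbar},$$
*where $e_-e^{-\phi/\hbar}$ is the normalized leading WKB solution of the linearized difference equation.*

The constructions in [KT2, I] transform isomonodromy systems. We use no Lax pair of the discrete equation. At $\hbar=0$ its phase space is an elliptic surface, and a simple turning point is the cusp of a fibre. We prove that the deformations of a neighborhood of this fibre carry a unique formal flat connection. By uniqueness, both the discrete equation and $(P_{\rm I})$ are restrictions of it. Gevrey estimates make this true up to exponentially small errors, and a $\bar\partial$-problem removes them. The idea of obtaining Painlevé flows from Kodaira–Spencer classes goes back to [STT].

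We do not claim Borel summability of the transformation. Turning points of other types and Stokes segments are not treated.

Section 2 contains the definitions and the facts we need about $(P_{\rm I})$. Section 3 constructs the connection. The two theorems are stated precisely and proved in Sections 4 and 5.

## 2. Discrete Painlevé equations with a small step

### 2.1. Equations and turning points

**Definition 2.1.** A *discrete Painlevé equation with step $\hbar$* consists of the following data:

- a smooth proper holomorphic family $\mathcal X$ of surfaces $X_{t,\hbar}$, for $(t,\hbar)$ near $0\in\mathbb C^2$;
- a holomorphic family $\omega$ of meromorphic 2-forms without zeros, with polar divisors $D$;
- a bimeromorphic map $T$ of $\mathcal X$ which covers $(t,\hbar)\mapsto(t+\hbar,\hbar)$ and preserves $\omega$.

We require two conditions.

(a) Each $X_{t,0}$ is a relatively minimal rational elliptic surface with a section. The map $T$ is biholomorphic near each irreducible fibre other than $D$, and maps that fibre to itself.

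(b) The integral of $\omega$ over the cycle in $X_{t,\hbar}\setminus D$ obtained by displacing a fibre is $\hbar$ times a unit.

A *solution* is a map $t\mapsto m(t)\in X_{t,\hbar}$ with $m(t+\hbar)=Tm(t)$.

This is the structure given by Sakai's construction [Sa], for all three types of equation. There $T$ is a translation in an affine Weyl group, and the integral in (b) is the period of the null root, which is the step. The map $T$ is indeterminate only along $(-2)$-curves, which at $\hbar=0$ lie in reducible fibres. At $\hbar=0$ it is a Mordell–Weil translation [Ts, CDT].

The integral in (b) is holomorphic in $(t,\hbar)$ and invariant under $t\mapsto t+\hbar$. Hence it is independent of $t$. We multiply $\omega$ by a unit function of $\hbar$ so that
$$\int_{\rm fibre}\omega=-2\pi i\hbar.\tag{2.1}$$

Singular points of the irreducible fibres are fixed points of $T|_{\hbar=0}$. They are the top terms of power series solutions. When exactly two of them merge, the fibre acquires a cusp.

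**Definition 2.2.** A point $p\in X_{0,0}\setminus D$ is a *simple turning point* if the fibre $F$ through $p$ has an ordinary cusp at $p$, and the differential of $T|_{X_{0,0}}$ at $p$ is not the identity.

Then $F$ has Kodaira type II. It is irreducible and homeomorphic to a sphere.

**Example 2.3.** Consider the $q$-Painlevé equation
$$f(qz)f(z/q)=\frac1{f(z)}-\frac1{zf(z)^2},\qquad q=e^\hbar.$$
Its fixed points at $q=1$ satisfy $f^4=f-1/z$, and it has simple turning points at $z^3=256/27$.

For the elliptic Painlevé equation, $T|_{\hbar=0}$ is translation by the difference of two disjoint sections. It therefore acts nontrivially on every fibre, and every cusp is a simple turning point (see the proof of Proposition 3.3).

### 2.2. A model near the cuspidal fibre

For small $a=(a_0,\dots,a_{11})\in\mathbb C^{12}$, consider the curves
$$C_{a,E}:\ y^2=4x^3+A(E)x+B(E),$$
$$A=2a_0+a_1E+\dots+a_4E^4,\qquad B=2E+a_5+a_6E+\dots+a_{11}E^6.$$
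With $E=z_1/z_0$ they sweep out a sextic surface in $\mathbb P(1,1,2,3)$. They all pass through the point $O=\{z_0=z_1=0\}$, where $v=-2x/y$ and $w=Ev$ are coordinates.

Let $W_{a,\hbar}$ be the blow-up of this surface at $(v,w)=(0,\hbar)$, and let $\mathcal W$ be the total space. We also write $F$ for the curve $y^2=4x^3$ in $W_{0,0}$. A neighborhood of it is covered by two polydiscs:

- $U_1=\{|x|<2,\ |y|<6\}$, on which $E$ is an implicit function of $(x,y,a)$;
- $U_2=\{|u|<2R,\ |v|<3\}$, where $R<1$ is small and
$$E=u+\frac\hbar v,\quad x=\frac{\xi}{v^2},\quad y=-\frac{2\xi}{v^3},\quad \xi^2=\xi^3+\tfrac14v^4A\,\xi+\tfrac14v^6B.\tag{2.2}$$

Here $v^4A$ and $v^6B$ are polynomials in $v$ and $w=\hbar+uv$, and $\xi$ is the root near $1$. Inequalities for $v$ always refer to this second chart.

The form $dE\wedge dx/y$ is holomorphic and nowhere zero in both charts. If $\vartheta_i$ is a primitive on $U_i$, its period is
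$$\oint_{E=0,\ |v|=3/2}(\vartheta_2-\vartheta_1).\tag{2.3}$$
This vanishes at $\hbar=0$. The integral of $\vartheta_1$ is always zero, because the circle bounds a holomorphic curve in $U_1$. For $a=0$ the form is $(1+O(v^5w))\,du\wedge dv$, and substituting $u=-\hbar/v$ gives the period $-2\pi i\hbar$.

We let $\omega$ be $dE\wedge dx/y$ times the unit function of $(a,\hbar)$ for which (2.1) holds. We define the Hamiltonian field $H_f$ by $\iota_{H_f}\omega=-df$. *Vertical* means tangent to the surfaces of a family.

On the line $a=(t,0,\dots,0)$ we have $E=y^2/2-2x^3-tx$ and $dE\wedge dx/y=dy\wedge dx$. The equation $(P_{\rm I})$ is the vector field
$$V_{\rm I}=\hbar\partial_t+y\partial_x+(6x^2+t)\partial_y.$$
It is holomorphic in the second chart too, since
$$V_{\rm I}u=-\hbar\Bigl(\frac{tv^2}{2\xi}+\frac{wv^3}{\xi^2}\Bigr),\qquad V_{\rm I}v=-2+3\xi+\frac{tv^4}{2\xi}.\tag{2.4}$$
It preserves $dy\wedge dx$, and hence its period. So $\omega=dy\wedge dx$ on this line. We identify a point of $W_{0,\hbar}$ near $F$ with the solution of $(P_{\rm I})$ having that initial value at $t=0$. The curve $v=0$ corresponds to solutions with a pole at $t=0$.

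Fix a smooth function $\chi(|v|)$ equal to $1$ for $|v|\le5/4$ and to $0$ for $|v|\ge7/4$, extended by zero. Then
$$\tilde E=E-\chi\hbar/v$$
is smooth near $F$ in $\mathcal W$. The sets where $|\tilde E|$, $|a|$ and $|\hbar|$ are small form a basis of neighborhoods of $F$.

**Lemma 2.4.** *Let $p\in F$ be a simple turning point. After multiplying $t,\hbar,\omega$ by a common constant, $(\mathcal X,\omega)$ is near $F$ the pull-back of the two charts of $(\mathcal W,\omega)$ by a holomorphic map $a=a(t,\hbar)$. We can make $|a(0,0)|$ as small as we wish.*

*Proof.* A section of $X_{0,0}$ is a $(-1)$-curve, so it deforms and can be contracted throughout the family. The contracted central surface is a weak del Pezzo surface of degree one. Its anticanonical ring has generators $z_0,z_1,x,y$ of degrees $1,1,2,3$ and one Weierstrass relation. Moreover $H^1(-nK)=0$ for $n\geq0$ [Dz]. Thus the generators and the relation extend holomorphically in $(t,\hbar)$. The map to the sextic contracts only $(-2)$-curves, which miss $F$.

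Choose $z_0=\omega^{-1}$, and choose $z_1$ to define $F$ on the central surface. The center of the blow-up lies on $z_0=0$, so it is $(v,w)=(0,k(t,\hbar))$. Since $X_{t,0}$ is elliptic, $k(t,0)=0$. The period (2.3) is divisible by $k$, so (2.1) shows that $k/\hbar$ is a unit. Multiplying $x$ and $y$ by the square and cube of a unit, we make $k/\hbar$ constant.

At $(t,\hbar)=0$ we have $A(0)=B(0)=0$. Also $b=B'(0)\neq0$, since the surface is smooth at $p$. Substitute $(\varepsilon^2x,\varepsilon^3y,2\varepsilon^6E/b)$ for $(x,y,E)$. Then $a(0,0)=O(\varepsilon^2)$, and for small $\varepsilon$ the two charts lie in any given neighborhood of $F$. The ratio $k/\hbar$ is still constant, and we multiply $t,\hbar,\omega$ by it. The two 2-forms have the same divisor and the same period, so they agree. ∎

This rescaling does not affect our theorems, because $(P_{\rm I})$ is homogeneous with weights $4,2,5$ for $t,\lambda,\hbar$.

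### 2.3. Stokes multipliers of $(P_{\rm I})$

We use the following facts from [Ka, §2] and [M, §2]. They are stated for $\hbar=1$, and carried to other $\hbar$ by scaling.

- The Stokes multipliers $s_k$, $k\in\mathbb Z/5$, are holomorphic first integrals of $(P_{\rm I})$. They determine the solution and satisfy $1+s_ks_{k+1}=-is_{k+3}$.
- For a solution with a pole at $t_*$, they are the Stokes multipliers of $Y''=(4z^3+2t_*z+2u)Y$. Here $u$ is the coordinate (2.2) at the pole. It equals $-14$ times the coefficient of $(t-t_*)^4$ in $\lambda$.

Thus $S=(is_0,is_1,is_2)$ is an injective holomorphic map to the surface
$$M=\{Q=0\}\subset\mathbb C^3,\qquad Q=\zeta_0\zeta_1\zeta_2-\zeta_0-\zeta_2-1.$$
The polynomial vector field $\mathbf n=-\partial_{\zeta_0}+\zeta_1^2\partial_{\zeta_1}-\zeta_1\zeta_2\partial_{\zeta_2}$ satisfies $\mathbf nQ=1$. So $M$ is smooth, and $\omega_M=\iota_{\mathbf n}(d\zeta_0\wedge d\zeta_1\wedge d\zeta_2)$ has no zeros on it. Write $S^*\omega_M=J\omega$. Since $S$ is injective, $J$ has no zeros.

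**Lemma 2.5.** *There is a constant $C$ with the following property. For each small $r>0$ and all sufficiently small $\hbar\ne0$, we have on $W_{0,\hbar}$*
$$\|S\|\le e^{Cr^{5/6}/|\hbar|}\quad\text{and}\quad |J|\ge1\qquad\text{for }|\tilde E|\le5r,$$
$$\|S\|\ge e^{r^{5/6}/(C|\hbar|)}\qquad\text{for }r/2\le|\tilde E|\le5r.$$

*Proof.* We first estimate the multipliers of the cubic oscillator, following [Si]. Let $Y(z;\alpha,\beta)$ solve $Y''=(z^3+\alpha z+\beta)Y$ with
$$Y\sim z^{-3/4}\exp(-\tfrac25z^{5/2}-\alpha z^{1/2})\qquad(z\to+\infty).$$
Put $\varpi=e^{2\pi i/5}$ and $Y_k=Y(\varpi^{-k}z;\varpi^{-2k}\alpha,\varpi^{2k}\beta)$. Then $|s_k|=\frac12|{\rm Wr}(Y_{k-1},Y_{k+1})|$, where $\alpha,\beta$ are fixed positive multiples of $t_*,u$. Let $|\alpha|\le1$.

Apply the Liouville–Green theorem [O, Ch. 6] for $z$ beyond a large multiple of $(1+|\beta|)^{1/3}$, and Gronwall's inequality on the remaining interval. This gives
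$$|s_k|\le\exp\bigl(C(1+|\beta|)^{5/6}\bigr).\tag{2.5}$$

If $|\arg\beta|\le2\pi/5$ and $\beta\to\infty$, the Liouville–Green theorem applies on the whole half-line $z\ge0$. It gives
$$Y(0)\sim\beta^{-1/4}e^{L},\qquad Y'(0)\sim-\beta^{1/4}e^{L},$$
where
$$L=\int_0^\infty\Bigl(\sqrt{z^3+\alpha z+\beta}-z^{3/2}-\tfrac12\alpha z^{-1/2}\Bigr)dz\sim K\beta^{5/6},\qquad K>0.$$
By cyclic symmetry, an arbitrary large $\beta$ may be assumed to satisfy $|\arg(-\beta)|\le\pi/5$. The formulas then apply to $Y_{\pm1}$, with exponents $L_{\pm1}$, and give
$${\rm Wr}(Y_{-1},Y_1)\sim2i\,e^{L_1+L_{-1}},\qquad {\rm Re}(L_1+L_{-1})\ge(\tfrac32K+o(1))|\beta|^{5/6}.\tag{2.6}$$
Since $\max_k|s_k|\le1+\|S\|^2$, this bounds $\|S\|$ from below.

The function $J$ is a first integral. By (2.4), its value at a pole is, up to sign, the coefficient of $du\wedge dt_*$ in $S^*\omega_M$. By (2.5) it is an entire function of $u$ of order less than one. It has no zeros, so it does not depend on $u$. Hence $|J|$ is bounded below at poles with small $t_*$, when $\hbar=1$. Scaling to general $\hbar$ multiplies $J$ by $\hbar^{-1}$.

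Now take a point with $r/2\le|\tilde E|\le5r$. The corresponding fibres at $\hbar=0$ are smooth. So the flow of $V_{\rm I}$ brings the point to $v=0$ in bounded time, with $t=O(\hbar)$ and $u=\tilde E+O(\hbar)$. After scaling to $\hbar=1$, we have $\alpha\to0$, and $|\beta|^{5/6}$ is comparable to $r^{5/6}/|\hbar|$. This proves all three bounds on the shell. The maximum principle for $S$ and $1/J$ extends the first two to its interior. ∎

### 2.4. Gevrey series

A series $\sum f_n\hbar^n$ with holomorphic coefficients is *Gevrey* if $|f_n|\le C^{n+1}n!$ locally uniformly. Cover a punctured neighborhood of $\hbar=0$ by three sectors of opening less than $\pi$. A *realization of exponent $c$* is a triple of bounded holomorphic functions, one for each sector, whose differences are $O(e^{-c/|\hbar|})$. We use the Borel–Ritt and Ramis–Sibuya theorems [L] in the following form.

**Lemma 2.6.** *Every Gevrey series is the asymptotic expansion of a realization. Every realization has a common Gevrey asymptotic expansion. If this expansion is zero and the exponent is $c$, the functions are $O(e^{-c'/|\hbar|})$ on slightly smaller sectors, for every $c'<c$.*

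The last assertion follows from the Cauchy–Heine formula. It bounds the $N$-th remainder by a constant times $N!(|\hbar|/c)^N+(C|\hbar|)^N$, and one takes $N=\lfloor c/|\hbar|\rfloor$.

After shrinking domains, products, derivatives, compositions and flows for bounded time are Lipschitz operations in the supremum norm. They therefore preserve realizations and their exponents, and they preserve Gevrey series. A formal identity built from these operations holds for realizations up to $O(e^{-c'/|\hbar|})$.

## 3. Rigidity of the cuspidal fibre

A *formal* object is a power series in $\hbar$ with holomorphic coefficients in each chart, compatible with the changes of charts.

### 3.1. Absence of automorphisms

The following lemma applies both to $\mathcal W$ and to $\mathcal X$, near $F$.

**Lemma 3.1.** *Let $G$ be a formal automorphism which fixes the parameters, preserves $\omega$, and preserves $E$ at $\hbar=0$. Then $G$ is the identity. Every formal vertical vector field preserving $\omega$ is zero.*

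*Proof.* The top term $G_0$ preserves $\omega$ and $E$, so it is a translation on each smooth fibre. The flow of $H_E$ is transitive on the smooth part of $F$. Applying this to the image of the section $v=0$, we get $G_0=\exp(\sigma H_E)$, where $\sigma$ is holomorphic in $E$ and the parameters. We show $\sigma=0$ by a flux computation.

Fix the parameters other than $\hbar$, and trivialize the family smoothly over real $\hbar$. The 2-form becomes $\omega+\hbar\beta+O(\hbar^2)$, where $\beta$ is closed. By (2.1), $\int_C\beta=-2\pi i$ for each fibre $C$.

Write $G=G_0\circ({\rm id}+\hbar Y)+O(\hbar^2)$, with $Y$ a smooth real vector field. Invariance of the 2-form gives
$$G_0^*\beta-\beta+d\iota_Y\omega=0.$$
Let $Z$ be the real vector field $\sigma H_E+\overline{\sigma H_E}$, and put
$$\alpha=\int_0^1\exp(sZ)^*\iota_Z\beta\,ds.$$
Then $d\alpha=G_0^*\beta-\beta$, so $\alpha+\iota_Y\omega$ is closed. It is exact near $F$, since $F$ has simply connected neighborhoods.

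Let $C$ be a nearby smooth fibre, and let $dz$ be its holomorphic 1-form with $dz(H_E)=1$. The form $\iota_Y\omega$ has type $(1,0)$, and the flow of $Z$ preserves $dz$. Therefore
$$0=\int_C(\alpha+\iota_Y\omega)\wedge dz=\int_C\iota_Z\beta\wedge dz=-dz(Z)\int_C\beta=2\pi i\sigma.$$
Thus $G_0$ is the identity.

Next let $Z_0+\hbar Z_1+\cdots$ be a formal vertical field preserving $\omega$. Its top term is Hamiltonian near $F$. The Hamiltonian is constant on the compact fibres, so $Z_0E=0$. What we have just proved applies to the flow of the field and gives $Z_0=0$. Dividing by $\hbar$ and repeating, we see that the field is zero.

Finally, $\log G$ is such a field. Hence $G$ is the identity. ∎

### 3.2. A Cousin problem

**Lemma 3.2.** *Let $g$ be holomorphic near $\{|E|\le R,\ 1\le|v|\le2\}$ for small $(a,\hbar)$. There are Gevrey series $f_1$ on $\{|E|<R\}\setminus\{|v|\le1\}$ and $f_2$ on $\{|u|<R,\ |v|<2\}$, holomorphic in $a$, such that*
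$$f_2(E-\hbar/v,v)-f_1=\hbar g\qquad(1<|v|<2).\tag{3.1}$$

*Proof.* We first split a bounded holomorphic function $h$ on the annulus $1<|v|<2$ of $C_{a,E}$. Consider
$$\frac1{2\pi i}\oint_{|v'|={\rm const}}\frac{y+y'}{x'-x}\,h(v')\,\frac{dx'}{2y'}.$$
The kernel has residue $1$ on the diagonal. As a function of $(x,y)$, its only other pole is at $O$, with polar part $v^{-1}dx'/y'$. Taking the contour on either side of the point $(x,y)$ gives
$$h=\pi_2h-\pi_1h+\frac{\ell(h)}v,\qquad\ell(h)=\frac1{2\pi i}\oint h\,\frac{dx}y.$$
Here $\pi_2h$ is holomorphic for $|v|<2$, and we normalize it to vanish at $v=0$. The function $\pi_1h$ is holomorphic outside $|v|\le1$. The integral formula shows that it is holomorphic on the total space, including the singular points of the fibres.

The operators $\pi_1,\pi_2,\ell$ are bounded in the supremum norm, uniformly in $(a,E)$. Indeed, each Cauchy integral is bounded on its own side of $|v|=3/2$, and the splitting identity bounds it on the other side.

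Write $f_i=\sum f_{i,n}\hbar^n$ and $g=\sum g_n\hbar^n$, with $g_{-1}=0$. Equation (3.1) reads
$$f_{2,n}-f_{1,n}=h_n,\qquad h_n=g_{n-1}-\sum_{j=1}^n\frac{\partial_E^jf_{2,n-j}}{j!\,(-v)^j}.$$
It is solved by $f_{i,n}=\varphi_n(E)+\pi_ih_n$, provided that all $\ell(h_n)$ vanish. We have $h_0=0$ and $\ell(v^{-1}\partial_Ef_{2,n})=\varphi_n'$. So the condition $\ell(h_{n+1})=0$ is
$$\varphi_n'=-\ell(g_n)+\sum_{j=2}^{n+1}\ell\Bigl(\frac{\partial_E^jf_{2,n+1-j}}{j!\,(-v)^j}\Bigr).$$
With $\varphi_n(0)=0$, this determines all coefficients recursively.

Put $b_n=n!\,(R-|E|)^{-n}$. If $|f|\le b_n$, Cauchy's inequality on a circle of radius $(R-|E|)j/(n+j)$ gives $|\partial_E^jf|/j!\le e^jb_{n+j}$. For $n\geq1$, the radial integral of $b_{n+1}$ is at most $2b_n$.

Let $|g_n|\le M_0^{n+1}$, and suppose $|f_{2,k}|\le M_1K^kb_k$ for $k<n$. The recursion gives, for $i=1,2$,
$$|f_{i,n}|\le CM_0^{n+1}+CM_1K^nb_n\Bigl(\sum_{j\ge1}e^jK^{-j}+2\sum_{j\ge2}e^jK^{1-j}\Bigr).$$
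For $K$ and $M_1$ large, this is at most $M_1K^nb_n$. ∎

### 3.3. The flat connection

**Proposition 3.3.** *On $\mathcal W$ there are unique formal vector fields $V_0,\dots,V_{11}$ which lift $\hbar\,\partial/\partial a_j$ and preserve $\omega$. They have the following properties.*

(i) *They are Gevrey and commute with each other.*

(ii) *At $\hbar=0$ we have $V_j=\sigma_j(a,E)H_E$.*

(iii) *On the line $a=(t,0,\dots,0)$ we have $V_0=V_{\rm I}$. In particular $\sigma_0(0,E)=1$.*

(iv) *Let $V$ be the lift of $\hbar\partial_t$ to $\mathcal X$ induced by $\sum_j(\partial_ta_j)V_j$. Then $T=\exp V$ formally. At $\hbar=0$ we have $V=\sigma(t,E)H_E$ with $\sigma(0,0)\neq0$.*

*Proof.* On each polydisc $U_i$, choose a holomorphic lift $\partial^{(i)}$ of $\partial/\partial a_j$ which preserves $\omega$. It is obtained from the coordinate lift by one integration.

The vertical 1-form $\iota_{\partial^{(1)}-\partial^{(2)}}\omega$ is closed on the overlap. The Lie derivative of $\vartheta_i$ along $\partial^{(i)}$ is closed, hence exact on $U_i$. Differentiating (2.3) along $\partial^{(1)}$ therefore shows that the period of this 1-form is the $a_j$-derivative of (2.1), which is zero. Thus $\partial^{(1)}-\partial^{(2)}=H_g$ for a holomorphic function $g$.

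With $f_i$ from Lemma 3.2, the fields $\hbar\partial^{(i)}+H_{f_i}$ agree on the overlap. They define $V_j$. Its top term is $H_{\varphi_0}$, which proves (ii).

Lemma 3.1 gives uniqueness. Applied to $[V_j,V_k]$ it gives (i). Its proof applies equally to the family over the line in (iii), and gives $V_0=V_{\rm I}$ there.

The top term of $V$ is tangent to compact fibres, so $\exp V$ is defined. Lemma 3.1 shows that $T^{-1}\circ\exp V$ is the identity. Since $dE(p)=0$, the differential of $T|_{X_{0,0}}$ at $p$ is $1+\sigma(0,0)N$, where $N\ne0$ is the nilpotent linear part of $H_E$. It differs from the identity exactly when $\sigma(0,0)\neq0$, that is, when $T$ acts nontrivially on $F$. ∎

## 4. Transformation to $(P_{\rm I})$ near a simple turning point

### 4.1. Assumptions and statements

We consider a discrete Painlevé equation normalized by (2.1), with a simple turning point $p\in F$. A subscript $\hbar$ on a subset of $\mathcal X$ or $\mathcal W$ means that $\hbar$ is fixed. Near $p$ we identify the threefolds $\mathcal X_\hbar$ with each other by the coordinates $(t,x,y)$.

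**Theorem 4.1.** *There exist a neighborhood $\mathcal N$ of $F$ in $\mathcal X$, a neighborhood $U$ of $p$ in $\mathcal X_0$, and constants $r_0,c_0,C>0$ with the following property. For every sufficiently small complex $\hbar\ne0$ there are holomorphic maps*
$$\Psi_\hbar:\mathcal N_\hbar\to\{\text{solutions of }(P_{\rm I})\},\qquad\Phi_\hbar=(t_{\rm I},x_{\rm I},y_{\rm I}):U\to\mathbb C^3$$
*satisfying the conditions below.*

(i) *$\Psi_\hbar\circ T=\Psi_\hbar$ wherever both sides are defined. In particular, the five functions $s_k\circ\Psi_\hbar$ are exact first integrals of the discrete equation.*

(ii) *On each surface $X_{t,\hbar}\cap\mathcal N$, the map $\Psi_\hbar$ is injective, and its image contains $\{|\tilde E|<r_0\}\subset W_{0,\hbar}$. It preserves $\omega$ up to $O(e^{-c_0/|\hbar|})$.*

(iii) *$\Phi_\hbar$ is biholomorphic onto a neighborhood of $0$. For $m\in U$ and $\lambda=\Psi_\hbar(m)$,*
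$$x_{\rm I}(m)=\lambda\bigl(t_{\rm I}(m)\bigr),\qquad y_{\rm I}(m)=\hbar\lambda'\bigl(t_{\rm I}(m)\bigr).$$

(iv) *There are holomorphic maps $\Phi_n$, with $\Phi_0$ biholomorphic and $\Phi_0(p)=0$, such that on $U$*
$$\Bigl|\Phi_\hbar-\sum_{n<N}\Phi_n\hbar^n\Bigr|\le C^{N+1}N!\,|\hbar|^N\qquad(N\ge1).$$

In the proof, all constants attached to $\mathcal W$ are fixed first. Lemma 2.4 is applied afterwards, with $|a(0,0)|$ as small as these constants require.

### 4.2. Construction of the formal transformation

Work near the point $a=x=y=0$ of $\mathcal W$. By Proposition 3.3 (ii) and (iii), the fields
$$Y_j=\hbar^{-1}\Bigl(V_j-\frac{\sigma_j}{\sigma_0}V_0\Bigr)\qquad(1\le j\le11)$$
are Gevrey power series. They satisfy $Y_ja_k=\delta_{jk}$ for $k\ge1$.

Let $\mathcal D$ be the module over formal power series generated by $V_0$ and the $Y_j$. Since the $V_j$ commute, the bracket of two generators is $V_0$ times a Laurent series in $\hbar$ with holomorphic coefficients. The bracket has no negative powers of $\hbar$, and $V_0|_{\hbar=0}\neq0$, so the Laurent series has none either. Thus $\mathcal D$ is involutive, and it is preserved by the flows of the $Y_j$.

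Let $\rho$ be the composition of the maps $m\mapsto\exp(-a_j(m)Y_j)(m)$ for $j=1,\dots,11$. It is a Gevrey retraction onto the threefold $a_1=\dots=a_{11}=0$ of $(P_{\rm I})$. Its differential sends $\mathcal D$ into the part of $\mathcal D$ tangent to this threefold, which is generated by $V_{\rm I}$.

Put $\iota(t,x,y)=(a(t,\hbar),x,y)$ and
$$\hat\Phi=\rho\circ\iota=\sum_n\Phi_n\hbar^n.$$
Write $\sum_n t_{{\rm I},n}\hbar^n$ for its first component. Then
$$d\hat\Phi(V)=\gamma\,V_{\rm I}\circ\hat\Phi,\qquad\gamma=\gamma_0+\hbar\gamma_1+\cdots.\tag{4.1}$$

**Lemma 4.2.** *We have $\gamma_0(p)\ne0$. The map $\Phi_0$ is biholomorphic near $p$, and $\Phi_0(p)=0$. At each zero of $H_E$ near $p$,*
$$dt_{{\rm I},0}=\gamma_0\,dt.\tag{4.2}$$

*Proof.* Since $\rho$ is a retraction and $a(0,0)$ is small, $d\Phi_0$ is injective on vertical planes near $p$. If $\gamma_0(p)=0$, then (4.1) would force $H_E$ to vanish on a curve in $X_{0,0}$ through $p$. But $p$ is an isolated zero there.

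The first component of (4.1) is $V(t_{\rm I})=\hbar\gamma$. At order zero it says that $t_{{\rm I},0}$ is constant along the fibres. Its vertical differential therefore vanishes at their singular points. At order one, evaluated at such a point, it gives $\partial_tt_{{\rm I},0}=\gamma_0$. This proves (4.2) and the invertibility of $\Phi_0$.

By (4.1), $\Phi_0(p)$ is a zero of $y\partial_x+(6x^2+t)\partial_y$ with nilpotent linear part. The only such zero is the origin. ∎

### 4.3. Approximate first integrals

Choose realizations of the $V_j$ in both charts. For each $\hbar$, use one sector containing it, and patch the two charts with $\chi$. This gives smooth fields $V_j^\flat$ of type $(1,0)$ on $\mathcal W_\hbar$, which lift $\hbar\,\partial/\partial a_j$.

By Lemma 2.6 there is $c>0$ such that the following statements hold up to $O(e^{-c/|\hbar|})$, together with any fixed number of derivatives:

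- the $V_j^\flat$ are holomorphic, commute, and preserve $\omega$;
- $V_0^\flat=V_{\rm I}$ over the line $a=(t,0,\dots,0)$;
- $T$ is the time-one map of the corresponding field $V^\flat$ on $\mathcal X_\hbar$.

By the last assertion of Lemma 2.6, $c$ depends only on $\mathcal W$. In particular it does not depend on the rescaling in Lemma 2.4.

Let $\theta>0$ be small. Call a quantity *moderate* if it is $O(e^{N\theta/|\hbar|})$, and *negligible* if it is $O(e^{(N\theta-c/N)/|\hbar|})$. Here $N$ must be independent of $\theta$ and of the equation. The implied constants and the bound on $|\hbar|$ may depend on both. Only finitely many values of $N$ occur below, so we fix $\theta$ such that every negligible quantity is exponentially small.

A negligible function with moderate derivatives up to order $k+1$ has negligible derivatives up to order $k$, on a slightly smaller set. This is the Landau–Kolmogorov interpolation inequality.

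With $C$ from Lemma 2.5, choose small numbers $r$ and $r_1<r/2$ such that
$$Cr^{5/6}\le\theta,\qquad Cr_1^{5/6}<\frac{r^{5/6}}{2C},\qquad\text{and put}\quad\Lambda=\exp\frac{r^{5/6}}{2C|\hbar|}.$$
Then $\Lambda$ is moderate. On $|\tilde E|\le4r$, so are $S$, its derivatives, and the inverse of $dS$. Moreover, as $\hbar\to0$,
$$\|S\|/\Lambda\to0\ \text{ for }|\tilde E|\le5r_1,\qquad\|S\|/\Lambda\to\infty\ \text{ for }r/2\le|\tilde E|\le5r.\tag{4.3}$$

The fields $V_j^\flat/\hbar$ define a smooth connection over the $a$-space. Let $P$ be the parallel transport to $W_{0,\hbar}$ along the segment from $a$ to $0$.

**Lemma 4.3.** *For sufficiently small $\delta>0$, the map $P$ is defined on $\{|a|<\delta,\ |\tilde E|<3r\}$ and changes $\tilde E$ by less than $r_1/4$. Its derivatives up to order three, and those of the inverse transport, are moderate. The quantities*
$$\bar\partial P,\qquad dP(V_j^\flat),\qquad (P^*\omega-\omega)|_{W_{a,\hbar}}$$
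*are negligible. On $\mathcal X_\hbar$, for small $t$, the distance between $P\circ T$ and $P$ is negligible.*

*Proof.* By Proposition 3.3 (ii), $V_j^\flat\tilde E$ and $\overline{V_j^\flat}\tilde E$ are $O(\hbar)$. So the transport changes $\tilde E$ by $O(\delta)$ and stays in a compact set.

Gronwall's inequality bounds its derivatives by a power of $|\hbar|^{-1}$ times $e^{C'\delta/|\hbar|}$, where $C'$ depends only on $\mathcal W$. Take $C'\delta\le\theta$.

The failure of the transport to preserve the complex structure or $\omega$ on the surfaces is the integral of the corresponding Lie derivative, transported along the path. Its derivative in a horizontal direction is the integral of the transported curvature. All these integrands are negligible. Since the horizontal spaces are complex subspaces, $\bar\partial P$ is negligible too.

The last assertion follows because $T$ is exponentially close to the time-one map of the horizontal field $V^\flat$. ∎

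### 4.4. Exact first integrals

Put $f=S\circ P$ on $\mathcal X_\hbar\cap\{|t|<2\delta_1,\ |\tilde E|<3r\}$, where $\delta_1$ is small. We correct $f$ in three steps.

*Step 1: invariance.* Let $\tau=t/\hbar$. Choose $\kappa\in C_c^\infty(-1,1)$ with $\sum_n\kappa(s+n)=1$. On the set
$$\Sigma=\{|{\rm Re}\,\tau|<3,\ |\hbar\,{\rm Im}\,\tau|<\delta_1,\ |\tilde E|<2r\}$$
define
$$f^\flat=\sum_n\kappa({\rm Re}\,\tau+n)\,f\circ T^n.$$
This makes sense because $\tilde E\circ T-\tilde E=O(\hbar)$. The map $f^\flat$ is exactly $T$-invariant. By Lemma 4.3 and interpolation, $f^\flat-f$ is negligible in $C^2$, and $\bar\partial f^\flat$ is negligible in $C^1$.

*Step 2: holomorphy.* Consider the $T$-invariant function
$$\psi=\frac{\|f^\flat\|^2}{\Lambda^2}+\frac{|\hbar\,{\rm Im}\,\tau|^2}{\delta_1^2}.$$
Up to a negligible term, its Levi form is $\Lambda^{-2}\|\partial f^\flat\|^2+|dt|^2/(2\delta_1^2)$. The differential of $(f,t)$ is injective with moderate inverse. Hence $\psi$ is strictly plurisubharmonic, and the inverse of its Levi form is moderate.

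By (4.3), the set $\Omega=\{m\in\Sigma:\psi(m)<1\}$ lies in $|\tilde E|<r$. So $T$ identifies the two ends of $\Omega$ in the direction of ${\rm Re}\,\tau$, and the quotient $\Omega/T$ is a complex threefold. The function $-\log(1-\psi)$ is a strictly plurisubharmonic exhaustion of it. Thus $\Omega/T$ is Stein. Its canonical bundle is trivialized by $\omega\wedge dt$.

We apply Hörmander's estimate for $(3,1)$-forms [D, Ch. VIII, Theorem 6.1]. It gives a map $h:\Omega/T\to\mathbb C^3$ with $\bar\partial h=\bar\partial f^\flat$ and
$$\int\|h\|^2e^{-\psi}\,|\omega\wedge dt|^2\le\int\|\bar\partial f^\flat\|^2_{i\partial\bar\partial\psi}\,e^{-\psi}\,|\omega\wedge dt|^2.$$
The right-hand side is negligible.

By (4.3), $\Omega$ contains a ball of radius comparable to $|\hbar|$ around each point of
$$\Sigma'=\{|{\rm Re}\,\tau|<2,\ |\hbar\,{\rm Im}\,\tau|<\delta_1/2,\ |\tilde E|<2r_1\}.$$
The interior estimate for $\bar\partial$ on these balls shows that $h$ is pointwise negligible on $\Sigma'$. Thus $g=f^\flat-h$ is holomorphic and $T$-invariant, and it differs negligibly from $f$ on $\Sigma'$.

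*Step 3: values in $M$.* The function $Q(g)$ is negligible, and $\mathbf nQ=1$. So the equation $Q(g+s\,\mathbf n(g))=0$ has a unique negligible root $s$. The resulting map
$$f^*=g+s\,\mathbf n(g):\Sigma'\to M$$
is holomorphic and $T$-invariant.

By the inverse function theorem and the bounds on $S$, we have $f^*=S\circ\Psi_\hbar$ with $\Psi_\hbar$ at negligible distance from $P$. Since $S$ is injective, $\Psi_\hbar$ is holomorphic and $T$-invariant.

We now extend $\Psi_\hbar$ by $T$-invariance to $\{|t|<\delta_2,\ |\tilde E|<3r_1/2\}$. A point reaches $\Sigma'$ after $O(\delta_2/|\hbar|)$ iterations, during which $\tilde E$ changes by $O(\delta_2)$. So the extension is possible for small $\delta_2$. It remains at negligible distance from $P$, by the last assertion of Lemma 4.3. Cauchy's estimates and interpolation give the same closeness in $C^1$.

Put $\mathcal N=\{|t|<\delta_2,\ |\tilde E|<r_1\}$ and $r_0=r_1/4$. We have proved (i). On each surface, $P^{-1}\circ\Psi_\hbar$ is negligibly close to the identity in $C^1$. It is therefore injective on $|\tilde E|<r_1$, and its image contains $|\tilde E|\le r_1/2$. Together with Lemma 4.3, this proves (ii).

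### 4.5. Construction of the exact transformation

Let $\rho_\hbar$ be the holomorphic map defined as $\rho$ was, using the realizations of the $V_j$ in the first chart. For small $a(0,0)$ and $U$, the flows which define $\rho_\hbar\circ\iota$ stay in $\{|a|<\delta,\ |\tilde E|<r_1\}$. The derivative of $P$ along these flows is negligible. Hence $P\circ\rho_\hbar\circ\iota$ is at negligible distance from $P\circ\iota$, and so from $\Psi_\hbar$.

Let $I_t$ be the exact flow of $(P_{\rm I})$ from time $t$ to time $0$. It differs negligibly from $P$ on $W_{(t,0,\dots,0),\hbar}$, and its inverse has a moderate Lipschitz constant. Let $t_{\rm I}$ be the first component of $\rho_\hbar\circ\iota$, and define
$$\Phi_\hbar(m)=\Bigl(t_{\rm I}(m),\ I_{t_{\rm I}(m)}^{-1}\bigl(\Psi_\hbar(m)\bigr)\Bigr).$$
This map is holomorphic and satisfies the identities in (iii) by construction.

It differs negligibly from $\rho_\hbar\circ\iota$, which has the Gevrey expansion $\hat\Phi$. Since $e^{-c_0/|\hbar|}\le N!(|\hbar|/c_0)^N$, this proves (iv). By Lemma 4.2, $\Phi_\hbar$ is biholomorphic after shrinking $U$. Theorem 4.1 is proved. ∎

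## 5. Connection formula on Stokes curves

### 5.1. Assumptions and statements

We keep the assumptions of Section 4.1. By Lemma 4.2, $\Phi_0$ maps the curve of singular points of the fibres onto $\{y=0,\ 6x^2+t=0\}$. By (4.2), $t^{1/2}$ is a coordinate on this curve. Denote its points by $m_0(t)$.

Let $\mu(t)^{\pm1}$ be the eigenvalues of the differential of $T|_{X_{t,0}}$ at $m_0(t)$, and put
$$\phi(t)=\int_0^t\log\mu(t)\,dt,\qquad\log\mu(0)=0.$$
Formula (5.3) below shows that $\mu\ne1$ for small $t\ne0$. So there is a unique formal solution $\hat m=m_0+\hbar m_1+\cdots$.

The linearization of the difference equation along $\hat m$ has formal solutions $(e_\pm(t)+O(\hbar))e^{\pm\phi/\hbar}$. The vectors $e_\pm$ are determined up to constant factors. We normalize them by
$$e_\pm(t)=t^{-1/8}\,\mathbf e(\pm t^{1/4}),\qquad\mathbf e\ \text{holomorphic at }0,\qquad\omega(e_+,e_-)=2.\tag{5.1}$$
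These conditions determine the pair up to a common sign. The proof below shows that they can be met.

Fix $\arg\hbar$, and fix a *Stokes curve*, that is, an arc from $t=0$ on which a branch of $\phi/\hbar$ is positive. In a small disc around $t=0$, define the sectors
$$Z_+=\{-\tfrac\pi2<\arg(\phi/\hbar)<\tfrac{3\pi}2\},\qquad Z_-=\{-\tfrac{3\pi}2<\arg(\phi/\hbar)<\tfrac\pi2\}.$$
Each has opening $8\pi/5$ at the origin.

**Theorem 5.1.** *There are exact solutions $m^\pm(t,\hbar)$ of the discrete Painlevé equation, holomorphic on a disc in $t$ independent of $\hbar$, such that $m^\pm\sim\hat m$ as $\hbar\to0$, locally uniformly in $Z_\pm$. Locally uniformly in $Z_+\cap Z_-$, and in any local coordinates on the surfaces,*
$$m^+-m^-=\pm\frac{i}{2\sqrt\pi}\,\hbar^{1/2}\bigl(e_-(t)+o(1)\bigr)e^{-\phi(t)/\hbar}.$$
*The sign depends on the choices of $\hbar^{1/2}$ and $\mathbf e$.*

### 5.2. Proof of the connection formula

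For $(P_{\rm I})$, put
$$\lambda_0=\sqrt{-t/6},\qquad k=\sqrt{12\lambda_0},\qquad\phi_{\rm I}=\int_0^tk\,dt.$$
We use Kapaev's result [Ka, Theorem 2.2 and (2.69)–(2.72)], rescaled. There are tritronquée solutions $\lambda^\pm$, asymptotic to the power series solution in the two sectors defined as above by $\phi_{\rm I}$. On the intersection of these sectors,
$$\lambda^+-\lambda^-=\pm\frac{i}{2\sqrt\pi}\,\hbar^{1/2}k^{-1/2}e^{-\phi_{\rm I}/\hbar}(1+o(1)).\tag{5.2}$$
By Cauchy's estimates, the formula may be differentiated with $\hbar\,d/dt$.

*The phase and the amplitudes.* Along $\hat m$, write $t_{\rm I}=t_0(t)+\hbar t_1(t)+\cdots$. By (4.2), $t_0'=\gamma_0(m_0)$ and $t_1=t_{{\rm I},1}(m_0)$. In particular $t_1$ is holomorphic in $t^{1/2}$.

Comparing linear parts in (4.1), and using $T=\exp V$, we get
$$\log\mu=t_0'\,k(t_0),\qquad\phi=\phi_{\rm I}\circ t_0.\tag{5.3}$$
By (4.2), $d\Phi_0$ maps vertical planes to vertical planes along $m_0$.

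Pull back the WKB solutions of the linearized $(P_{\rm I})$ by $\hat\Phi$, and project them along $V$ to the vertical planes. They solve the linearization of $V$, and hence that of $T$. The projection changes them only at order $\hbar$. Their leading amplitudes are therefore
$$e_\pm=k^{-1/2}e^{\pm kt_1}(d\Phi_0)^{-1}(\partial_x\pm k\partial_y),\qquad k=k(t_0(t)).\tag{5.4}$$
Since $k$ is $t^{1/4}$ times a unit in $t^{1/2}$, these have the form required in (5.1).

To check the last condition in (5.1), note that the pull-back of $\omega$ by $(t,x,y)\mapsto I_t(x,y)$ is
$$dy\wedge dx-\hbar^{-1}dE\wedge dt.$$
Indeed, this form restricts to $dy\wedge dx$ and annihilates $V_{\rm I}$. By Theorem 4.1 (ii) and (iii), its pull-back by $\Phi_\hbar$ to $X_{t,\hbar}$ is $\omega$, up to an exponentially small error.

At $m_0(t)$ the vertical differentials of $t\circ\Phi_\hbar$ and $E\circ\Phi_\hbar$ are both $O(\hbar)$. So the second term disappears as $\hbar\to0$, and $d\Phi_0$ is symplectic on these vertical planes. Hence $\omega(e_+,e_-)=2$.

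*The exact solutions.* The $\lambda^\pm$ are rescalings of fixed solutions, so their initial values satisfy $\tilde E\to0$. By Theorem 4.1 (i) and (ii), the equations
$$\Psi_\hbar\bigl(m^\pm(t,\hbar)\bigr)=\lambda^\pm$$
define holomorphic solutions of the difference equation on a fixed disc.

Let $\Gamma^\pm(s)=(s,\lambda^\pm(s),\hbar\,d\lambda^\pm/ds)$. On compact subsets of the sectors, near $s=0$, these curves lie in $\Phi_\hbar(U)$. By Theorem 4.1 (ii) and (iii), $\Phi_\hbar^{-1}\circ\Gamma^\pm$ is a reparametrization of the graph of $m^\pm$. So $m^\pm$ has an asymptotic expansion in $Z_\pm$. It is a formal solution with top term $m_0$, hence it equals $\hat m$.

Finally, fix $t$ in a compact subset of $Z_+\cap Z_-$. Put $s=t_{\rm I}(m^-(t,\hbar))$ and $\Delta=\Gamma^+(s)-\Gamma^-(s)$. Then
$$\Phi_\hbar^{-1}\Gamma^+(s)-\Phi_\hbar^{-1}\Gamma^-(s)=(d\Phi_0)^{-1}\Delta+O(|\hbar||\Delta|).$$
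By (4.2), the $t$-component of this difference is $O(|\hbar||\Delta|)$. Since $dm^+/dt$ is bounded, it follows that
$$m^+(t,\hbar)-m^-(t,\hbar)=(d\Phi_0)^{-1}\Delta+O(|\hbar||\Delta|).$$
We have $s=t_0+\hbar t_1+O(\hbar^2)$, so $\phi_{\rm I}(s)=\phi+\hbar kt_1+O(\hbar^2)$. Substituting (5.2) and (5.4) gives the formula. ∎
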